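\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\app}{{\rm app}}
\newcommand{\eqdefa}{\buildrel\hbox{{\rm \footnotesize def}}\over =}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[A norm-dense set of global solutions]{Global regularity for a norm-dense set of initial data in the Navier-Stokes equations with an arbitrary force}
\author{Claude}
\date{Autonomous unpublished manuscript}

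\begin{abstract}
In \cite{cg} and \cite{cgp}, global smooth solutions of the three dimensional Navier-Stokes equations were obtained from large data varying slowly in one direction. Here nothing is assumed about the size or the shape of the data, and any Schwartz force is allowed. We prove that on $\R^2\times\TT$, every smooth initial datum generates a global smooth solution after the addition of a perturbation whose gradient is arbitrarily small, uniformly in space and with any number of derivatives. The perturbation is also small in $\dot H^s$, so that globally regular data are dense in $\dot H^s$ for every $s\geq2$. On $\R^3$, a perturbation with small gradient makes the life span as long as we wish, and an arbitrarily small change of the force then makes the solution global. The proof uses planar flows of very small vorticity to produce a prescribed large strain.
\end{abstract}

\maketitle

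\section{Introduction}

This paper is concerned with the incompressible Navier-Stokes system
$$
(NS)\qquad
\begin{cases}
\partial_t u+u\cdot\nabla u-\Delta u=-\nabla p+f\quad\text{in}\quad \R^+\times\Omega\\
\dive u=0\\
u|_{t=0}=u_0,
\end{cases}
$$
where $\Omega$ is $\R^2\times\TT$, with $\TT=\R/\mathbb Z$, or $\R^3$. The datum $u_0$ is divergence free and belongs to $H^\infty\eqdefa\bigcap_m H^m$. The force $f$ is a {\it Schwartz force}: it is smooth on $\R^+\times\Omega$, and all its derivatives decay rapidly in $(t,x)$. There is a unique maximal solution in $C([0,T^\star);H^\infty)$, and we denote by $\cG_f$ the set of data for which $T^\star=\infty$. Our aim is to show that $\cG_f$ is dense for norms which control any number of derivatives, whatever the force.

\subsection{Review of some known results}

We first recall which large data are known to be globally regular, and then what is known about singularities and about density.

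\subsubsection{Large solutions with a special structure}
Let $f=0$. J.~Leray \cite{leray} constructed global weak solutions, and showed that the solution is global and smooth if $\|u_0\|_{L^2}\|\nabla u_0\|_{L^2}$ is small in $\R^3$. The smallness condition was later relaxed in a chain of scale invariant spaces, from H.~Fujita and T.~Kato \cite{fk} to H.~Koch and D.~Tataru \cite{kt}.

Results for large data exploit the nonlinear term, most often through the good behaviour of two dimensional flows. This is so for thin domains (G.~Raugel and G.~Sell \cite{rs}) and for fast rotation (A.~Babin, A.~Mahalov and B.~Nicolaenko \cite{bmn}). J.-Y.~Chemin and I.~Gallagher \cite{cg} treated data of any size which vary slowly in the vertical direction. With M.~Paicu \cite{cgp}, they reached the ill prepared data
$$
\Bigl(v_0^h(x_h,\e x_3),\frac1\e v_0^3(x_h,\e x_3)\Bigr)
$$
on $\TT^2\times\R$, for a small profile which is analytic in $x_3$. We refer to \cite{pz} and \cite{fujii} for later classes of data with a large vertical component. Each of these theorems describes the vicinity of a particular family of flows. As for the whole set of globally regular data, it is open and connected (see \cite{gip}).

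\subsubsection{Singularities and density results}
In September 2026, OpenAI \cite{openai} announced that a smooth force can produce a singularity in finite time; a simplified proof is given by Z.~Lei and X.~Ren in \cite{leiren}. So for a general force one cannot expect $\cG_f$ to contain all data, and the natural question is whether singularities survive a small change of the datum. The question of solvability for most initial conditions goes back at least to A.~Fursikov \cite{fursikov1}.

The classical density theorem, also due to A.~Fursikov \cite{fursikov2}, fixes the datum and perturbs the force in a weak norm. In the opposite direction, S.~Cao, Z.~Chi and P.~Nie \cite{ccn} study the density of the forces which produce a singularity. A.~Cheskidov and H.~Hou \cite{ch} associate to any datum on the torus a weak solution which is smooth for $t>0$; it is built by convex integration and need not be the strong solution. None of these results is used below.

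\subsection{Statement of the main results}
For an integer $m\geq0$, let
$$
\|w\|_{X^m}\eqdefa\|\nabla w\|_{W^{m,\infty}}+\|\nabla^2w\|_{H^m}.
$$
In our main theorem the force is left unchanged.

\begin{theo}\label{th1}
{\sl Let $\Omega=\R^2\times\TT$. Let $f$ be a Schwartz force and let $u_0\in H^\infty$ be divergence free. For any integer $m$ and any $\delta>0$, there is a divergence free vector field $w_0\in C^\infty_c(\Omega)$ such that
$$
|w_0(0)|+\|w_0\|_{X^m}\leq\delta
$$
and such that $u_0+w_0$ generates a global smooth solution of $(NS)$ with force $f$.}
\end{theo}

In the whole space we obtain the following statement.

\begin{theo}\label{th2}
{\sl Let $\Omega=\R^3$, and let $f$ and $u_0$ be as above. For any integer $m$ and any positive $\delta$ and $T$, there are a divergence free vector field $w_0\in C_c^\infty(\R^3)$ and a Schwartz force $f'$, equal to $f$ for $t\leq T$, such that
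$$
|w_0(0)|+\|\nabla w_0\|_{W^{m,\infty}}+\|f'-f\|_{L^1(\R^+;H^m)}\leq\delta
$$
and such that $u_0+w_0$ generates a global smooth solution of $(NS)$ with force $f'$. In particular, the life span of the solution with datum $u_0+w_0$ and force $f$ exceeds $T$.}
\end{theo}

{\bf Remarks}
\begin{itemize}
\item By Theorem~\ref{th1}, $\cG_f$ is dense for the norm of $\dot H^s(\R^2\times\TT)$ for every $s\geq2$. Every singularity on $\R^2\times\TT$, forced or not, is removed by a perturbation of the datum whose vorticity is arbitrarily small in $C^m$. The values of the period and of the viscosity are irrelevant, by scaling.

\item The perturbation satisfies $|w_0(x)|\leq C\delta(1+|x|)$, but it is spread over a huge region and its energy is large. We do not prove density in the inhomogeneous space $H^m$, and we do not decide whether unforced solutions can blow up.

\item On $\R^3$ we do not know how to obtain $T^\star=\infty$ with $f'=f$. The periodic direction is used in Theorem~\ref{th1} only for large times, where it provides a spectral gap. The small correction $f'-f$ replaces this gap. It resembles the phantom force of \cite{cmsz}.

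\item In \cite{cg} and \cite{cgp} a large, nearly two dimensional flow is the solution to be constructed. Here such a flow is a tool: it flattens the given datum, which is then dissipated. The use of a fast irrotational flow for such a purpose recalls the return method of J.-M.~Coron \cite{coron}, with the difference that our flow must be created, and must remain harmless, without any control.

\item That a small vorticity spread over many scales creates a large strain is the phenomenon behind the example of H.~Bahouri and J.-Y.~Chemin \cite{bc} and the ill-posedness theorems of J.~Bourgain and D.~Li \cite{bl} and of T.~Elgindi and I.-J.~Jeong \cite{ej}. Lemma~\ref{BS} is a crude form of the key lemma of A.~Kiselev and V.~\v Sver\'ak \cite{ks}, and the model of Section~\ref{model} is a planar analogue of the fundamental model of T.~Elgindi \cite{elgindi}. What we add is that the strain can be prescribed as a function of time, and that the flows producing it can be arranged so as never to become unstable.
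\end{itemize}

\section{Structure of the proof}

\subsection{Reduction to a system with a linear strain}
We write $x=(x_h,x_3)$ and $Dx\eqdefa(x_1,-x_2,0)$. A {\it rate} is a bounded continuous function $a$ on $\R^+$. A {\it background} is a field $V=a(t)Dx+W$, where $a$ is a rate and $W$ is divergence free and continuous in time with values in $W^{k,\infty}$ for all $k$. We consider
$$
(NS_V)\qquad \partial_tw+V\cdot\nabla w+w\cdot\nabla V+w\cdot\nabla w-\Delta w=-\nabla p+f,\qquad\dive w=0.
$$
When $V=a(t)Dx$ we call this system $(NS_a)$; thus $(NS_0)$ is $(NS)$. Let
$$
F_\lambda\eqdefa\diag(\lambda,\lambda^{-1},1)\quad\text{and}\quad\lambda(t)\eqdefa\exp\int_0^ta(t')\,dt'.
$$
The change of variables $x=F_{\lambda(t)}y$ removes the unbounded drift, and turns $\Delta$ and $\dive$ into operators whose coefficients depend on $t$ only. Hence the classical theory applies. There is a unique maximal solution in $C([0,T^\star);H^\infty)$, the usual energy estimates are justified, and the solution can be continued as long as its $H^1$ norm is bounded.

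A {\it planar} field is a field $(U(x_h),0)$ with $U\in H^\infty(\R^2)$ and $\dive U=0$. We identify it with $U$, and its curl with the scalar $\omega=\partial_1U_2-\partial_2U_1$. A {\it planar solution} of $(NS_a)$ is always understood without force. It is global, since
\begin{equation}\label{vort}
\partial_t\omega+(aDx+U)\cdot\nabla\omega-\Delta\omega=0.
\end{equation}
If $U$ is a planar solution of $(NS_a)$ and $w$ solves $(NS_{aDx+U})$, then $U+w$ solves $(NS_a)$.

Let $\cD$ be the set of divergence free fields $w_0\in H^\infty$ such that $x_j\curl w_0\in H^\infty$ for $j=1,2$. For a planar field, this refers to $\R^2\times\TT$. The next two lemmas are proved in Section~\ref{secstab}.

\begin{lemma}\label{stab}
{\sl Let $m\geq3$ and $M>0$. There is a constant $C_M$ with the following property. Let $w^\app$ solve $(NS_V)$ on $[0,T]$ with force $f+r$, and assume that
$$
T+\int_0^T\bigl(\|\nabla V\|_{W^{m,\infty}}+\|w^\app\|_{H^{m+1}}\bigr)dt\leq M.
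$$
If $\rho\eqdefa\|w_0-w^\app(0)\|_{H^m}+\|r\|_{L^1(0,T;H^m)}\leq C_M^{-1}$, then the solution $w$ with datum $w_0$ and force $f$ exists on $[0,T]$, and $\|w-w^\app\|_{L^\infty(0,T;H^m)}\leq C_M\rho$.}
\end{lemma}

\begin{lemma}\label{backg}
{\sl Let $m\geq3$, and let $V=aDx+W$, where $W$ is a planar solution of $(NS_a)$ with datum in $\cD$ (possibly $W=0$). Let $w$ solve $(NS_V)$ on $[0,T]$ with a datum in $\cD$ and a Schwartz force. Let $(V_n)$ be backgrounds such that, uniformly on $[0,T]$, the sequence $(1+|x_h|)^{-1}V_n$ is bounded in $L^\infty$, the sequence $\nabla V_n$ is bounded in $W^{m,\infty}$, and $V_n\to V$ in $C^{m+1}_{\rm loc}$. Then for large $n$ the solution $w_n$ of $(NS_{V_n})$ with the same datum and force exists on $[0,T]$, and $w_n\to w$ in $C([0,T];H^m)$.}
\end{lemma}

We shall see that a suitable rate regularizes the solution. This alone proves nothing about $(NS)$, since flows with linear growth have infinite energy and can be quite pathological (see \cite{miller}). The problem is to imitate $a(t)Dx$ by true solutions.

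\subsection{Definition of the planar flows}
\subsubsection{Study of a model problem}\label{model}
This paragraph is heuristic. Consider a planar vorticity, odd in $x_1$ and in $x_2$, of size $1/\log L$ and spread over the scales $L^{1/2}\leq|x_h|\leq L$. It tends to $0$ when $L\to\infty$, yet the strain it induces at the origin does not, because every dyadic scale contributes. At the scale $|x_h|=L^\sigma$ the velocity is close to $A(t,\sigma)Dx$, where $A$ collects the contributions of the larger scales. This linear flow stretches the vorticity at that scale by the factor $e^{s(t,\sigma)}$, with $\partial_ts=A$, and so changes its contribution to the smaller scales. We get a closed system for $s$, which is \eqref{goursat} below. By choosing the angular profile of the vorticity, we can choose when a scale contributes.

Such a flow has a huge Reynolds number, and we cannot follow it for large times. But if its strain is a small constant, the maximum principle keeps the strain small forever, and the flow cannot excite the vertical modes. We therefore build a large strain as a sum of many small ones, carried by {\it blocks} whose sizes are widely separated. Each block is taken so large that the smaller ones have been dissipated before it ceases to obey the model.

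\subsubsection{The blocks}
We fix a nonnegative function $\beta\in C_c^\infty((1/2,1))$ of integral $1$. For a {\it profile} $g\in C_c^\infty(\R)$, let
\begin{equation}\label{defQ}
Q_g(s)\eqdefa\int_\R\frac{g(\tau+s)}{\cosh^2(2\tau)}\,d\tau.
\end{equation}
The kernel has integral $1$, so $|Q_g|\leq\|g\|_{L^\infty}$. Also $|Q_g(s)|+|Q_g'(s)|\leq C_ge^{-4|s|}$. Given a rate $a$, we define $s$ and $A$ on $\R^+\times\R$ by
\begin{equation}\label{goursat}
\partial_ts=A,\qquad s(0,\sigma)=0,\qquad A(t,\sigma)=a(t)+\int_\sigma^\infty\beta(\sigma')\,Q_g\bigl(s(t,\sigma')\bigr)\,d\sigma'.
\end{equation}
This is a globally Lipschitz differential equation in the space of bounded continuous functions of $\sigma$. Its solution is smooth in $\sigma$, and $|A-a|\leq\|g\|_{L^\infty}$.

\begin{defi}
{\sl The rate $\Psi_ga$ is defined by $\Psi_ga(t)\eqdefa A(t,0)$. For $L\geq e$ and $x\in\R^2$, let
$$
\ell\eqdefa\log L,\qquad\sigma(x)\eqdefa\frac{\log|x|}{\ell},\qquad G_s(x)\eqdefa\frac\pi2\sgn(x_1x_2)\,g\Bigl(\frac12\log\Bigl|\frac{x_2}{x_1}\Bigr|+s\Bigr).
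$$
The block $U_0^L$ of profile $g$ is the planar field with vorticity $\omega_0^L\eqdefa\ell^{-1}\beta(\sigma(x))\,G_0(x)$.}
\end{defi}

The function $\omega_0^L$ is smooth, compactly supported, and odd in each variable. Hence $U_0^L$ belongs to $\cD$ and to $\dot H^{-1}(\R^2)$, and it vanishes at the origin.

\subsection{Main steps of the proof}
The theorems follow from four propositions. In the first one, $\Omega$ is either of our two domains. We say that a divergence free field is {\it band limited} if its Fourier transform is smooth and compactly supported in $\{\xi_2\neq0\}$. Such fields are dense among divergence free fields in any $H^k$. They are curls of rapidly decreasing potentials, so by truncation the divergence free fields of $C_c^\infty$ are dense as well.

\begin{prop}\label{flatten}
{\sl Let $u_0$ be band limited and let $f$ be a Schwartz force. Let $m\geq3$, $T_1\geq4$ and $\kappa>0$. There are a number $d>0$ and a rate $b\geq0$, supported in $[0,T_1]$ and with $b(0)=0$, such that the solution $w$ of $(NS_b)$ with datum $u_0(\cdot-de_1)$ and force $f(t,\cdot-de_1)$ exists on $[0,T_1]$ and satisfies
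$$
\sup_{T_1-1\leq t\leq T_1}\|w(t)\|_{H^m}<\kappa.
$$}
\end{prop}

The second one justifies the model.

\begin{prop}\label{block}
{\sl Let $a$ be a rate, $g$ a profile, and $U^L$ the planar solution of $(NS_a)$ with datum $U^L_0$. With an absolute constant $C_0$, we have for all $t\geq0$
\begin{equation}\label{apriori}
\|\curl U^L(t)\|_{L^\infty}\leq\frac{C_0\|g\|_{L^\infty}}{\log L}\quad\text{and}\quad\|\curl U^L(t)\|_{L^2}\leq C_0\|g\|_{L^\infty}L.
\end{equation}
For any $T$ and $k$, when $L\to\infty$, the family $\nabla U^L$ is bounded in $L^\infty(0,T;W^{k,\infty})$ and
\begin{equation}\label{conv}
aDx+U^L\longrightarrow(\Psi_ga)Dx\quad\text{in}\quad L^\infty(0,T;C^k_{\rm loc}).
\end{equation}
Finally,
\begin{equation}\label{initsmall}
\limsup_{L\to\infty}\|U^L_0\|_{X^k(\R^2)}\leq C_0|Q_g(0)|.
\end{equation}}
\end{prop}

The third one says that a weak constant strain can be used as a clock, to trigger any pulse.

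\begin{prop}\label{reach}
{\sl Let $\e$ and $\gamma$ be positive, and let $b\geq0$ be a compactly supported rate with $b(0)=0$. There are profiles $g_1,\dots,g_J$ with $\|g_j\|_{L^\infty}\leq\e/4$ and $Q_{g_j}(0)=0$, such that the rates defined by $a_0\equiv\e$ and $a_j=\Psi_{g_j}a_{j-1}$ all tend to $\e$ at infinity, and
$$
\|a_J-(\e+b)\|_{L^\infty}\leq\gamma.
$$}
\end{prop}

The clock is itself produced by one block. Let $\chi\in C_c^\infty(\R;[0,1])$ be equal to $1$ near $0$, and let $g^n\eqdefa\e\chi(\cdot/n)$. Then $Q_{g^n}\to\e$ locally uniformly, and $|s|\leq\e t$ in \eqref{goursat} when $a=0$. Therefore
\begin{equation}\label{clock}
|\Psi_{g^n}0|\leq\e\quad\text{and}\quad\Psi_{g^n}0\longrightarrow\e\quad\text{uniformly on bounded intervals.}
\end{equation}

The last proposition is specific to $\R^2\times\TT$. Let $\Pi v$ be the planar field obtained by averaging $(v^1,v^2)$ in $x_3$, and let
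$$
N(v)\eqdefa\|\curl\Pi v\|_{L^2}+\|v-\Pi v\|_{H^1}\leq C\|v\|_{H^1}.
$$

\begin{prop}\label{late}
{\sl There is an absolute constant $c>0$ with the following property. Let $v$ solve $(NS_a)$ on $[0,T]\times\R^2\times\TT$ with a Schwartz force $f$. Assume that $|a|\leq c$ on $[T,\infty)$ and $\|f\|_{L^1(T,\infty;H^1)}\leq c$. Assume also that $v(T)=U+v'$, where $N(v')\leq c$ and $U$ is a planar field such that, for some $L\geq e$,
$$
\|\curl U\|_{L^\infty}\leq\frac c{\log L}\quad\text{and}\quad\|\curl U\|_{L^2}\leq cL.
$$
Then $v$ is global, and $\liminf_{t\to\infty}N(v(t))=0$.}
\end{prop}

It is essential that $c$ does not depend on $L$.

\subsection{Proof of Theorem~\ref{th1} assuming the propositions}
As $\|w\|_{X^m}+|w(0)|\leq C\|w\|_{H^{m+3}}$, we may assume that $u_0$ is band limited. Choose $T_1\geq4$ such that $\|f\|_{L^1(T_1,\infty;H^1)}\leq c$, and choose $\kappa$ such that $\|v\|_{H^3}<\kappa$ implies $N(v)<c$. Proposition~\ref{flatten} provides $b$ and $d$. We translate the origin, so that the datum and the force are now $u_0^d\eqdefa u_0(\cdot-de_1)$ and $f^d\eqdefa f(t,\cdot-de_1)$.

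Let us say that $v_0\in\cD$ is {\it regular for the rate $a$} if there is $T\geq T_1$ such that $|a|\leq c$ on $[T,\infty)$, the solution $v$ of $(NS_a)$ with datum $v_0$ and force $f^d$ exists on $[0,T]$, and $N(v(T))<c$. By Proposition~\ref{late} with $U=0$, this solution is then global, and $N(v(t))<c$ for arbitrarily large $t$.

\begin{lemma}\label{step}
{\sl Assume that $\limsup_{t\to\infty}|a(t)|<c$ and $C_0\|g\|_{L^\infty}\leq c$. If $v_0$ is regular for $\Psi_ga$, then $v_0+U_0^L$ is regular for $a$ when $L$ is large enough.}
\end{lemma}

\begin{proof}
Let $v$ be the global solution of $(NS_{\Psi_ga})$ with datum $v_0$. Choose $T\geq T_1$ such that $N(v(T))<c$ and $|a|\leq c$ on $[T,\infty)$. This time does not depend on $L$. The solution of $(NS_a)$ with datum $v_0+U_0^L$ is $U^L+v^L$, where $v^L$ solves $(NS_{aDx+U^L})$ with datum $v_0$. By Proposition~\ref{block} and Lemma~\ref{backg}, $v^L$ exists on $[0,T]$ for large $L$ and tends to $v$ in $C([0,T];H^3)$. Thus $N(v^L(T))<c$ for large $L$. By \eqref{apriori}, Proposition~\ref{late} applies with $U=U^L(T)$. So $U^L+v^L$ is global, and $N(U^L+v^L)<c$ at some later time.
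\end{proof}

Let $\e>0$ be small; in particular $2\e<c$ and $C_0\e\leq c$. By Lemma~\ref{backg}, if $\e$ and $\gamma$ are small enough, then $u_0^d$ is regular for every rate $a$ such that $\|a-(\e+b)\|_{L^\infty}\leq\gamma$. It is therefore regular for the rate $a_J$ of Proposition~\ref{reach}.

We apply Lemma~\ref{step} with the profiles $g_J,g_{J-1},\dots,g_1$, in this order. We obtain a sum $W_0'$ of $J$ blocks such that $u_0^d+W_0'$ is regular for the constant rate $\e$. Since $Q_{g_j}(0)=0$, Inequality \eqref{initsmall} allows us to impose $\|W'_0\|_{X^m}\leq\e$.

By \eqref{clock} and Lemma~\ref{backg}, the field $u_0^d+W_0'$ is regular for $\Psi_{g^n}0$ if $n$ is large. One more application of Lemma~\ref{step}, with $a=0$, yields a sum of blocks $W_0$ such that $u_0^d+W_0$ is regular for the rate $0$ and
\begin{equation}\label{W0}
W_0(0)=0\quad\text{and}\quad\|W_0\|_{X^m(\R^2)}\leq(C_0+2)\e.
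\end{equation}
Translating back, we find that $u_0+W_0(\cdot+de_1)$ belongs to $\cG_f$. Moreover $|W_0(de_1)|\leq Cd\e$, and $\e$ was chosen after $d$, so the perturbation is as small as required.

By Lemma~\ref{stab} and Proposition~\ref{late}, all data in $H^\infty$ which are close enough to this one in $H^3$ also belong to $\cG_f$. We may thus replace the total perturbation by a divergence free field of $C_c^\infty$. Theorem~\ref{th1} is proved. \qed

\subsection{Proof of Theorem~\ref{th2} assuming the propositions}
We use the following case of the main theorem of \cite{cg}.

\smallskip
{\sl Let $v_0^h(x_h,z)$ be a horizontal vector field with $\dive_hv_0^h=0$, all of whose derivatives belong to $L^2(\R^3)\cap L^2(\R_z;\dot H^{-1}(\R^2))$. If $\mu>0$ is small enough, the datum $(v_0^h(x_h,\mu x_3),0)$ generates a global smooth solution of $(NS)$ on $\R^3$ with $f=0$.}
\smallskip

We may assume that $m\geq3$ and that $u_0$ is band limited. Let $\kappa\in(0,1)$, and choose $T_1\geq\max(4,T+2)$ such that $\|f\|_{L^1(T_1-1,\infty;H^m)}\leq\kappa$. We apply Proposition~\ref{flatten} on $\R^3$ with $m+1$ in place of $m$, and we translate the origin as before.

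Let $W_0\in\cD$ be planar, and let $W$ be the corresponding planar solution of $(NS_a)$. We say that $W_0$ is {\it suitable for $a$} if the solution $w$ of $(NS_{aDx+W})$ on $\R^3$, with datum $u_0^d$ and force $f^d$, exists on $[0,T_1]$ and satisfies
\begin{equation}\label{suit}
\sup_{T_1-1\leq t\leq T_1}\|w(t)\|_{H^{m+1}}<\kappa.
\end{equation}
Thus $0$ is suitable for $b$. Suitability is preserved by a small uniform change of the rate on $[0,T_1]$: apply Lemma~\ref{backg} first to $W$, seen on $\R^2\times\TT$, and then to $w$.

If $W_0$ is suitable for $\Psi_ga$, then $W_0+U_0^L$ is suitable for $a$ when $L$ is large. Indeed, the planar solution of $(NS_a)$ with this datum is $U^L+W^L$. By Proposition~\ref{block} and Lemma~\ref{backg}, $W^L$ tends in $C([0,T_1];H^k(\R^2))$, for all $k$, to the planar solution $W$ of $(NS_{\Psi_ga})$ with datum $W_0$. So Lemma~\ref{backg} applies on $\R^3$ to the backgrounds $aDx+U^L+W^L$, whose limit is $(\Psi_ga)Dx+W$. Using Proposition~\ref{reach} and \eqref{clock} exactly as above, we get a sum of blocks $W_0$ which satisfies \eqref{W0} and is suitable for the rate $0$.

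We now truncate $W_0$ in the vertical direction. By the theorem quoted above, for small $\mu$ the datum $\chi(\mu x_3)W_0(x_h)$ generates a global smooth solution $V^\mu$ of the unforced system. Let $(W(z;t,x_h),P(z;t,x_h))$ be the two dimensional solution with datum $\chi(z)W_0$, and its pressure. It is a smooth, compactly supported function of $z$ with values in $C([0,T_1];H^k(\R^2))$, for all $k$. The field $V^\app\eqdefa(W(\mu x_3;t,x_h),0)$ is divergence free, and it solves $(NS)$ with the force
$$
\bigl(-\mu^2\partial_z^2W,\ \mu\,\partial_zP\bigr)(\mu x_3;t,x_h),
$$
which is $O(\mu^{1/2})$ in $L^\infty(0,T_1;H^k(\R^3))$. Lemma~\ref{stab}, with background $V^\app$ and $w^\app=0$, shows that $V^\mu-V^\app$ tends to $0$ in $C([0,T_1];H^k)$. Hence Lemma~\ref{backg} applies to the backgrounds $V^\mu$, whose limit is $W(0;\cdot)$. For small $\mu$, the solution $w$ of $(NS_{V^\mu})$ with datum $u_0^d$ and force $f^d$ therefore satisfies \eqref{suit}.

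Let $\zeta(t)$ be a smooth function with values in $[0,1]$, equal to $1$ for $t\leq T_1-2/3$ and to $0$ for $t\geq T_1-1/3$. Then $V^\mu+\zeta w$ is a global smooth solution of $(NS)$ with force
$$
f'=\zeta f^d+\zeta'w+(\zeta^2-\zeta)\,w\cdot\nabla w,\quad\text{and}\quad\|f'-f^d\|_{L^1(\R^+;H^m)}\leq C\kappa.
$$
Its datum is $u_0^d+\chi(\mu x_3)W_0$. By \eqref{W0}, the perturbation is as small as required if $\e$, and then $\mu$, are small.

By the energy inequality, $\|V^\mu\|_{L^2}\|\nabla V^\mu\|_{L^2}$ is below Leray's threshold at some time larger than $T_1$. By Lemma~\ref{stab}, global regularity thus persists when the perturbation of the datum, and the last two terms of $f'$, are replaced by close approximations in $C_c^\infty$. Theorem~\ref{th2} is proved. \qed

\section{Stability on bounded time intervals}\label{secstab}

\begin{proof}[Proof of Lemma~\ref{stab}]
The difference $z=w-w^\app$ satisfies
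$$
\partial_tz+(V+w^\app+z)\cdot\nabla z+z\cdot\nabla(V+w^\app)-\Delta z=-\nabla p-r.
$$
In the $H^m$ energy estimate, the terms where the drift is not differentiated vanish. Hence
$$
\frac d{dt}\|z\|_{H^m}\leq C\bigl(\|\nabla V\|_{W^{m,\infty}}+\|w^\app\|_{H^{m+1}}+\|z\|_{H^m}\bigr)\|z\|_{H^m}+\|r\|_{H^m}.
$$
As long as $\|z\|_{H^m}\leq1$, Gronwall's lemma gives $\|z\|_{H^m}\leq e^{CM}\rho$. A continuation argument concludes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{backg}]
We first check that $x_j\nabla w$ belongs to $L^\infty(0,T;H^k)$ for $j=1,2$ and all $k$. The field $\varpi=\curl w$ satisfies
$$
\partial_t\varpi+(V+w)\cdot\nabla\varpi-\varpi\cdot\nabla(V+w)-\Delta\varpi=\curl V\cdot\nabla w-w\cdot\nabla\curl V+\curl f.
$$
The field $x_j\varpi$ solves the same equation, with the right-hand side multiplied by $x_j$ and the additional source $(V+w)^j\varpi-2\partial_j\varpi$. Since $|V|\leq C(1+|x_h|)$, the $H^k$ energy estimate (with truncated weights) and Gronwall's lemma bound $x_h\varpi$ in $H^k$, provided that $x_h\curl V$ is bounded with all its derivatives. This proviso is void when $W=0$. Applying that case to $W$ itself shows that it holds in general.

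Now $\widehat{\nabla w}=M(\xi)\widehat\varpi$, with $M$ smooth outside the origin and homogeneous of degree $0$, and $|\nabla M|\,|\widehat\varpi|\leq C|\widehat w|$. Thus $\|x_j\nabla w\|_{H^k}\leq C\|x_j\varpi\|_{H^k}+C\|w\|_{H^k}$, which proves the claim.

The field $w$ solves $(NS_{V_n})$ with the additional force
$$r_n=(V_n-V)\cdot\nabla w+w\cdot\nabla(V_n-V).
$$
By the claim and dominated convergence, $r_n\to0$ in $L^1(0,T;H^m)$. Lemma~\ref{stab} concludes.
\end{proof}

\section{The action of a strain on a three dimensional flow}

In this section we prove Proposition~\ref{flatten}. Let $\PP$ be the Leray projector, and let
$$
\mathcal T_\lambda h\eqdefa\PP\bigl(F_\lambda^{-1}h(F_\lambda^{-1}\cdot)\bigr).
$$
The operator $Dx\cdot\nabla+D$ maps gradients to gradients. Hence, if $\lambda'=a\lambda$, the field $w=\mathcal T_{\lambda(t)}h$ solves
\begin{equation}\label{lin}
\partial_tw+aDx\cdot\nabla w+aDw=-\nabla p.
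\end{equation}
We treat first the case $f=0$, and we restore the force at the end.

\subsection{Dissipation of a flattened datum}
Let $\xi=F_\lambda\eta$, so that $\eta=(\xi_1/\lambda,\lambda\xi_2,\xi_3)$. The Fourier transform of $\mathcal T_\lambda u_0$ at $\eta$ is the projection on $\eta^\perp$ of $F_\lambda^{-1}\widehat u_0(\xi)$. This projection does not change if we subtract $\xi_2^{-1}\widehat u_0^{\,2}(\xi)\,\eta$, which leaves the vector
$$
\Bigl(\frac1\lambda\Bigl(\widehat u_0^{\,1}-\frac{\xi_1}{\xi_2}\widehat u_0^{\,2}\Bigr),\ 0,\ \widehat u_0^{\,3}-\frac{\xi_3}{\xi_2}\widehat u_0^{\,2}\Bigr)(\xi).
$$
Since $u_0$ is band limited, we get for $\lambda\geq1$, with constants depending on $u_0$ only,
\begin{equation}\label{Tl}
|\widehat{\mathcal T_\lambda u_0}(\eta)|\leq C|\widehat u_0(F_\lambda\eta)|,\quad\text{and}\quad|\eta|\geq\lambda/C\ \text{ on the support.}
\end{equation}

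Let $v$ be the solution of the unforced system $(NS)$ with datum $\mathcal T_\lambda u_0$. We use the estimate of Z.~Lei and F.~Lin \cite{leilin}. Let $[v]_j\eqdefa\int|\eta|^j|\widehat v|\,d\eta$, where the integral is a sum in $\eta_3$ if $x_3\in\TT$. The Fourier transform of the equation gives
$$
\frac d{dt}[v]_{-1}+[v]_1\leq C[v]_0^2\leq C[v]_{-1}[v]_1.
$$
By \eqref{Tl}, $[v(0)]_{-1}\leq C/\lambda$. So if $\lambda$ is large, $v$ is global and
\begin{equation}\label{lip}
\int_0^\infty\|\nabla v\|_{L^\infty}dt\leq C\int_0^\infty[v]_1\,dt\leq\frac C\lambda\cdot
\end{equation}
By \eqref{Tl} again, $\|v(t)\|_{L^2}\leq\|v(0)\|_{L^2}\leq C$, and Duhamel's formula yields
$$
\|v(1)\|_{L^2}\leq\|e^{\Delta}\mathcal T_\lambda u_0\|_{L^2}+\int_0^1\|v\|_{L^2}\|\nabla v\|_{L^\infty}dt\leq\frac C\lambda\cdot
$$
For every $k$ we have
$$
\frac d{dt}\|v\|_{H^k}^2+2\|\nabla v\|_{H^k}^2\leq C_k\|\nabla v\|_{L^\infty}\|v\|_{H^k}^2.
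$$
With \eqref{lip}, this gains one derivative on any time interval of length $1/m$. After $m$ steps we obtain $\|v(t)\|_{H^m}\leq C/\lambda$ for all $t\geq2$. We fix $\lambda$ such that this bound is less than $\kappa$.

\subsection{A short pulse}
For $\Lambda\geq1$, let $b_\Lambda(t)\eqdefa\Lambda\beta(\Lambda t)\log\lambda$ and $\lambda_\Lambda(t)\eqdefa\exp\int_0^tb_\Lambda$. On $[0,1/\Lambda]$, the field $w^\app=\mathcal T_{\lambda_\Lambda(t)}u_0$ is bounded in $H^{m+2}$ independently of $\Lambda$. By \eqref{lin}, it solves $(NS_{b_\Lambda})$ with the force $w^\app\cdot\nabla w^\app-\Delta w^\app$, whose norm in $L^1(0,1/\Lambda;H^m)$ is $O(1/\Lambda)$. As $\int b_\Lambda=\log\lambda$ is fixed, Lemma~\ref{stab} applies. The value at time $1/\Lambda$ of the unforced solution of $(NS_{b_\Lambda})$ with datum $u_0$ therefore tends to $\mathcal T_\lambda u_0$ in $H^m$.

By Lemma~\ref{stab} once more, if $\Lambda$ is large, this solution exists on $[0,T_1]$ and its $H^m$ norm is less than $\kappa$ on $[T_1-1,T_1]$. By Lemma~\ref{backg}, the same is true of the unforced solution $\widetilde w$ of $(NS_b)$, where
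$$
b(t)\eqdefa b_\Lambda(t)+\nu\, t\,(T_1-t)_+
$$
and $\nu>0$ is small. From now on $\lambda(t)=\exp\int_0^tb$. This function is strictly increasing on $[0,T_1]$.

\subsection{Averaging of the force}
Far from the origin, the strain carries the fluid quickly through the region where the force acts. Let $w$ be the solution of $(NS_b)$ with datum $u_0(\cdot-de_1)$ and force $f(t,\cdot-de_1)$. The field $w(t,x+\lambda(t)de_1)$ solves $(NS_b)$ with datum $u_0$ and force
$$
f_d(t,x)\eqdefa f\bigl(t,x+(\lambda(t)-1)de_1\bigr).
$$
It is enough to show that it exists on $[0,T_1]$ and tends to $\widetilde w$ when $d\to\infty$. Let
$$
h(t,y)\eqdefa F_{\lambda(t)}f(t,F_{\lambda(t)}y)\quad\text{and}\quad h_d(t,y)\eqdefa h\bigl(t,y+(1-\lambda(t)^{-1})de_1\bigr).
$$
Then $\mathcal T_{\lambda(t)}h_d(t)=\PP f_d(t)$. So the field
$$
z_d(t)\eqdefa\mathcal T_{\lambda(t)}\int_0^th_d(t')\,dt'
$$
solves \eqref{lin}, with $a=b$ and with $f_d$ added on the right. For all $k$ and $t\leq T_1$,
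$$
\|z_d(t)\|_{H^k}^2\leq C\int_0^{T_1}\!\!\int_0^{T_1}\bigl|\langle h_d(t'),h_d(t'')\rangle_{H^k}\bigr|\,dt'dt''.
$$
If $t'\neq t''$, the relative translation between the two factors tends to infinity with $d$. By dominated convergence, $z_d\to0$ in $C([0,T_1];H^k)$. Thus $\widetilde w+z_d$ solves $(NS_b)$ with the force $f_d+r_d$, where
$$
r_d=-\Delta z_d+\widetilde w\cdot\nabla z_d+z_d\cdot\nabla\widetilde w+z_d\cdot\nabla z_d\longrightarrow0\quad\text{in}\quad L^1(0,T_1;H^m).
$$
Lemma~\ref{stab} ends the proof of Proposition~\ref{flatten}. \qed

\section{The strain generated by a block}

In this section we prove Proposition~\ref{block}. Here $x\in\R^2$, and we drop the superscript $L$. We have $U=K\star\omega$ with $K(x)=x^\perp/(2\pi|x|^2)$. Equation \eqref{vort} preserves the oddness of $\omega$ in each variable, and does not increase its $L^p$ norms. This gives \eqref{apriori}, and more precisely
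\begin{equation}\label{Lp}
\|\omega(t)\|_{L^\infty}\leq C/\ell\quad\text{and}\quad\|\omega(t)\|_{L^2}\leq CL/\ell.
\end{equation}
In the rest of this section, the constants may depend on $a$, $g$, $T$ and $k$, but not on $L$.

\subsection{The Biot-Savart law}
\begin{lemma}\label{BS}
{\sl Let $\omega\in L^1\cap W^{1,\infty}$ be odd in each variable, let $U=K\star\omega$, and let
$$
q(r)\eqdefa\frac1\pi\int_{|y|>r}\frac{y_1y_2}{|y|^4}\,\omega(y)\,dy.
$$
Then $\nabla U(0)=q(0)D$, and $|U(x)-q(|x|)Dx|\leq C\|\omega\|_{L^\infty}|x|$ with an absolute constant.}
\end{lemma}

\begin{proof}
The region $|y|\leq2|x|$ contributes $O(\|\omega\|_{L^\infty}|x|)$ to $U(x)$. For $|y|>2|x|$, we write
$$
K(x-y)=K(-y)+x\cdot\nabla K(-y)+O(|x|^2|y|^{-3}).
$$
The first term is odd in $y$, whereas $\omega(-y)=\omega(y)$, so it does not contribute. In the second one, the off-diagonal entries of $\nabla K$ are even in $y_1$, and the diagonal ones are $\pm y_1y_2/(\pi|y|^4)$. It therefore contributes $q(2|x|)Dx$. The remainder contributes $O(\|\omega\|_{L^\infty}|x|)$, and $|q(2r)-q(r)|\leq C\|\omega\|_{L^\infty}$. The formula for $\nabla U(0)$ follows from the same symmetries, since $\omega(0)=0$.
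\end{proof}

With the change of variable $\tan\varphi=e^{2\tau}$, for which $d\varphi=d\tau/\cosh(2\tau)$ and $\cos\varphi\sin\varphi=1/(2\cosh(2\tau))$, we find
\begin{equation}\label{ang}
\frac1\pi\int_0^{2\pi}\cos\varphi\,\sin\varphi\;G_s(\cos\varphi,\sin\varphi)\,d\varphi=Q_g(s).
\end{equation}

\subsection{Bounds on the derivatives}
We split $K$ smoothly at $|x|=1$. Derivatives are put on $\omega$ in the inner part, and on $K$ in the outer part. In the first inequality below we also split at $|x|=L$, and use the Cauchy-Schwarz inequality beyond. This gives
\begin{align*}
\|\nabla U\|_{L^\infty}&\leq C\bigl(\|\nabla\omega\|_{L^\infty}+\ell\|\omega\|_{L^\infty}+L^{-1}\|\omega\|_{L^2}\bigr)\leq C\bigl(1+\|\nabla\omega\|_{L^\infty}\bigr),\\
\|\nabla^jU\|_{L^\infty}&\leq C\bigl(\|\nabla^j\omega\|_{L^\infty}+\|\omega\|_{L^\infty}\bigr)\quad\text{for}\quad j\geq2.
\end{align*}
Initially, $|\nabla^j\omega_0|\leq C\ell^{-1}|x|^{-j}$, and $L^{1/2}\leq|x|\leq L$ on the support. We differentiate \eqref{vort} at most $k$ times and apply the maximum principle. With $y(t)=\|\omega(t)\|_{W^{k,\infty}}$ and $k\geq1$, we get
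$$
y(t)\leq\frac C\ell+C\int_0^t\bigl(1+y(t')\bigr)y(t')\,dt'.
$$
So for large $L$ we have, on $[0,T]$,
\begin{equation}\label{ders}
\|\nabla U\|_{L^\infty}\leq C\quad\text{and}\quad\|\omega\|_{W^{k,\infty}}+\sum_{j=2}^k\|\nabla^jU\|_{L^\infty}\leq\frac C\ell\cdot
\end{equation}

\subsection{Comparison with the model}
Let $s$ and $A$ solve \eqref{goursat}, and let
$$
\omega^\app(t,x)\eqdefa\ell^{-1}\beta(\sigma(x))\,G_{s(t,\sigma(x))}(x).
$$
It is supported in $L^{1/2}\leq|x|\leq L$, and $|\nabla^j\omega^\app|\leq C\ell^{-1}|x|^{-j}$ on $[0,T]$. Let $q$ and $q^\app$ be associated with $\omega$ and $\omega^\app$ as in Lemma~\ref{BS}. Since $dr/r=\ell\,d\sigma$, Identity \eqref{ang} gives
\begin{equation}\label{qapp}
q^\app(t,|x|)=A(t,\sigma(x))-a(t).
\end{equation}
We have $Dx\cdot\nabla G_s=-\partial_sG_s$ and $|Dx\cdot\nabla\sigma|\leq1/\ell$. As $\partial_ts=A$, it follows that
$$
\bigl|\partial_t\omega^\app+A(t,\sigma(x))\,Dx\cdot\nabla\omega^\app\bigr|+|\Delta\omega^\app|\leq C\ell^{-2}.
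$$
Let $\rho\eqdefa\omega-\omega^\app$. For $r\geq1$, we split the integral defining $q-q^\app$ at $|y|=L$. By \eqref{Lp} and the same bounds for $\omega^\app$,
\begin{equation}\label{qdiff}
|(q-q^\app)(t,r)|\leq C\bigl(\ell\|\rho\|_{L^\infty}+L^{-1}\|\rho\|_{L^2}\bigr)\leq C\bigl(\ell\|\rho\|_{L^\infty}+\ell^{-1}\bigr).
\end{equation}
By Lemma~\ref{BS} and \eqref{qapp}, we thus have, for $|x|\geq1$,
$$
\bigl|aDx+U-A(t,\sigma(x))Dx\bigr|\leq C\bigl(\ell\|\rho\|_{L^\infty}+\ell^{-1}\bigr)|x|.
$$
Multiplying by $|\nabla\omega^\app|$, we infer that
$$
\bigl|\partial_t\rho+(aDx+U)\cdot\nabla\rho-\Delta\rho\bigr|\leq C\bigl(\|\rho\|_{L^\infty}+\ell^{-2}\bigr).
$$
As $\rho(0)=0$, the maximum principle and Gronwall's lemma give $\|\rho\|_{L^\infty}\leq C\ell^{-2}$ on $[0,T]$.

By \eqref{qapp} and \eqref{qdiff}, $q(t,1)=\Psi_ga(t)-a(t)+O(1/\ell)$. Moreover $|q(t,0)-q(t,1)|\leq C\|\nabla\omega\|_{L^\infty}\leq C/\ell$. Hence $U(t,0)=0$ and $\nabla U(t,0)=(\Psi_ga-a)(t)D+O(1/\ell)$. With \eqref{ders}, this proves \eqref{conv}.

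\subsection{Size of the initial block}
We have $\|\nabla^2U_0\|_{H^k}\leq C\|\nabla\omega_0\|_{H^k}\leq C\ell^{-1/2}$. By \eqref{ders}, only $\|\nabla U_0\|_{L^\infty}$ remains to be estimated. Let $x\neq0$, and split $\omega_0$ by a smooth radial cut-off, equal to $1$ for $|y|\leq2|x|$ and to $0$ for $|y|\geq3|x|$. The inner part is $O(1/\ell)$, and its gradient is $O(1/(\ell|x|))$ for $|y-x|\leq|x|/2$. It therefore contributes $O(1/\ell)$ to the singular integral $\nabla U_0(x)$. In the outer part, $\nabla K(x-y)=\nabla K(-y)+O(|x||y|^{-3})$. Thus
$$
\nabla U_0(x)=q(0,|x|)D+O(1/\ell)=Q_g(0)\Bigl(\int_{\sigma(x)}^\infty\beta\Bigr)D+O(1/\ell).
$$
This gives \eqref{initsmall}, and Proposition~\ref{block} is proved. \qed

\section{The rates produced by a chain of blocks}

In this section we prove Proposition~\ref{reach}. Norms are uniform norms on $\R^+$. Let $\cK$ be the closed set of rates $a$ such that
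$$
a\geq\e/2,\qquad a(0)=\e\quad\text{and}\quad\lim_{t\to\infty}a(t)=\e.
$$
It contains $a^\star\eqdefa\e+b$. We call a profile {\it admissible} if $\|g\|_{L^\infty}\leq\e/4$ and $Q_g(0)=0$. For $a\in\cK$, let $s_a(t)\eqdefa\int_0^ta$.

\begin{lemma}\label{Psi}
{\sl Let $g$ be admissible. For $a\in\cK$, the rate $\Psi_ga$ equals $\e$ at $t=0$ and tends to $\e$ at infinity. The map $\Psi_g$ is Lipschitz on $\cK$, and for $\theta\in(0,1)$,
$$
\|\Psi_{\theta g}a-a-\theta\,Q_g\circ s_a\|\leq C_{g,\e}\,\theta^2.
$$}
\end{lemma}

\begin{proof}
In \eqref{goursat} we have $A\geq\e/4$, hence $s\geq\e t/4$. On this range $|Q_g|+|Q_g'|\leq C_ge^{-\e t}$, which gives the first assertion. Consider two rates $a$ and $\widetilde a$ of $\cK$, and let $y(t)\eqdefa\int_0^t\sup_\sigma|A-\widetilde A|\,dt'$. Then
$$
y'\leq\|a-\widetilde a\|+C_ge^{-\e t}y.
$$
So $y\leq Ct\|a-\widetilde a\|$, and then $y'\leq C\|a-\widetilde a\|$. Finally, for the profile $\theta g$ we have $|s-s_a|\leq\theta\e t/4$. Hence $|Q_g(s)-Q_g(s_a)|\leq C\theta te^{-\e t}\leq C\theta$.
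\end{proof}

\begin{lemma}\label{wiener}
{\sl Let $a\in\cK$, and let $h$ be a continuous function on $\R^+$ which vanishes at $0$ and at infinity. Then $h$ is a uniform limit of functions $Q_g\circ s_a$ with $Q_g(0)=0$.}
\end{lemma}

\begin{proof}
The Fourier transform of $\cosh^{-2}(2\tau)$ is $(\pi\xi/4)/\sinh(\pi\xi/4)$, which never vanishes. So a finite measure which annihilates all the functions $Q_g$ is zero, and these functions are dense in $C_0(\R)$. Since $s_a$ is a homeomorphism of $\R^+$, we can approximate $h\circ s_a^{-1}$, extended by $0$ on $\R^-$. The value $Q_g(0)$ is then small, and we cancel it by subtracting from $g$ a small multiple of a fixed profile.
\end{proof}

Let $\cR$ be the set of rates obtained from the constant $\e$ by finitely many maps $\Psi_g$ with admissible profiles, all intermediate and final rates being in $\cK$. We must show that $a^\star$ lies in the closure $\overline\cR$.

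We apply I.~Ekeland's principle \cite{ekeland} to the function $\|\cdot-a^\star\|$ on the complete metric space $\overline\cR$. It provides $a\in\overline\cR$ such that
\begin{equation}\label{eke}
\|a'-a^\star\|\geq\|a-a^\star\|-\frac12\|a'-a\|\quad\text{for all}\quad a'\in\overline\cR.
\end{equation}
Let $h\eqdefa a^\star-a$, and assume that $r\eqdefa\|h\|$ is positive. By Lemma~\ref{wiener}, there is a profile $g$ with $Q_g(0)=0$ and $\|Q_g\circ s_a-h\|\leq\min(r,\e)/8$. For small $\theta>0$ the profile $\theta g$ is admissible, and by Lemma~\ref{Psi},
$$
a'\eqdefa\Psi_{\theta g}a=a+\theta h+\theta h_1\quad\text{with}\quad\|h_1\|\leq\min(r,\e)/4.
$$
Since $a\geq\e/2$ and $a^\star\geq\e$, we have $a'\geq\e/2+\theta\e/4$. By continuity, $\Psi_{\theta g}$ maps the elements of $\cR$ close to $a$ into $\cK$, hence into $\cR$. So $a'\in\overline\cR$. But
$$
\|a'-a^\star\|\leq r-\frac34\theta r\quad\text{and}\quad\|a'-a\|\leq\frac54\theta r,
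$$
which contradicts \eqref{eke}. Thus $r=0$, and Proposition~\ref{reach} is proved. \qed

\section{Estimates for large times}

In this section we prove Proposition~\ref{late}. The argument is of the type used in thin domains \cite{rs}. The point is that the large planar flow enters only through a uniformly local norm of its gradient. All constants are absolute.

Let $W\eqdefa\Pi v$, $z\eqdefa v-W$, $V\eqdefa aDx+W$ and $\omega\eqdefa\curl W$. The horizontal part $z^h$ of $z$ has zero average in $x_3$. We have
\begin{align}
\partial_tz+V\cdot\nabla z+z^h\cdot\nabla_hV-\Delta z&=-\nabla p+({\rm Id}-\Pi)(f-z\cdot\nabla z),\label{eqz}\\
\partial_t\omega+V\cdot\nabla\omega-\Delta\omega&=\curl\Pi(f-z\cdot\nabla z).\label{eqom}
\end{align}
Let $E\eqdefa\|z\|_{H^1}^2$ and $Y\eqdefa\|\nabla z\|_{H^1}^2$. By the Poincar\'e and Sobolev inequalities,
\begin{equation}\label{poinc}
\|z^h\|_{H^2}^2\leq CY\quad\text{and}\quad\|z\cdot\nabla z\|_{L^2}^2+\|z^3z^h\|_{L^2}^2\leq CEY.
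\end{equation}

\subsection{The planar part}
For $t\geq T$ we write $\omega=\omega_1+\omega_2$. Here $\omega_1$ solves \eqref{eqom}, with the same drift $V$, with zero right-hand side and with $\omega_1(T)=\curl U$. Its $L^2$ and $L^\infty$ norms do not increase. The energy estimate for $\omega_2$ gives
\begin{equation}\label{om2}
\frac d{dt}\|\omega_2\|_{L^2}^2+\|\nabla\omega_2\|_{L^2}^2\leq CEY+C\|f\|_{H^1}\|\omega_2\|_{L^2},\qquad\|\omega_2(T)\|_{L^2}\leq c.
\end{equation}
Let $S(t)\eqdefa\sup_{x_h}\|\nabla V(t)\|_{L^2(B(x_h,1))}$. The field $\nabla W$ is the image of $\omega$ by a singular integral operator, which is bounded on $L^2$ and has a kernel $O(|x|^{-2})$. We split $\omega_1$ according to whether the distance to $x_h$ is less than $2$, between $2$ and $2L$, or more than $2L$. We obtain
\begin{equation}\label{S}
S\leq C\bigl(|a|+\|\omega_1\|_{L^\infty}\log L+L^{-1}\|\omega_1\|_{L^2}+\|\omega_2\|_{L^2}\bigr)\leq C\bigl(c+\|\omega_2\|_{L^2}\bigr).
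\end{equation}

\subsection{The three dimensional part}
Summing Sobolev inequalities over unit cubes, we have for any function $h$
$$
\int|\nabla V|\,|h|^2\,dx\leq CS\|h\|_{H^1}^2\quad\text{and}\quad\bigl\||\nabla V|\,h\bigr\|_{L^2}\leq CS\|h\|_{H^2}.
$$
We take the scalar product of \eqref{eqz} with $z-\Delta z$. As $V$ is horizontal and divergence free, the terms containing $V$ are bounded by
$$
C\int|\nabla V|\bigl(|z^h|^2+|\nabla z|^2+|z^h|\,|\Delta z|\bigr)dx\leq CSY.
$$
The cubic term is bounded by $\|z\cdot\nabla z\|_{L^2}\|\Delta z\|_{L^2}\leq CE^{1/2}Y$. Hence, for some absolute $c_1>0$,
$$
\frac{dE}{dt}+c_1Y\leq C\bigl(S+E^{1/2}\bigr)Y+C\|f\|_{H^1}E^{1/2}.
$$
As long as $C(S+E^{1/2})\leq c_1/2$, we infer that $E(t)+\int_T^tY\leq Cc^2$. Then \eqref{om2} gives $\|\omega_2\|_{L^2}\leq Cc$, and \eqref{S} gives $S\leq Cc$. If $c$ is small enough, a continuation argument shows that these bounds hold as long as the solution exists.

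In particular $\|\nabla v\|_{L^2}$ stays bounded. The $L^2$ norm of $v$ grows at most exponentially, by the energy estimate. So $v$ is global, and $\int_T^\infty Y\,dt$ is finite.

\subsection{Decay}
Let $\overline z^{\,3}$ be the average of $z^3$ in $x_3$. By \eqref{eqz}, \eqref{eqom} and \eqref{poinc}, both $\omega$ and $\overline z^{\,3}$ solve on $\R^2$ an equation of the form
$$
\partial_th+V\cdot\nabla h-\Delta h=\dive h_1+h_2,\qquad h_1\in L^2(T,\infty;L^2),\quad h_2\in L^1(T,\infty;L^2).
$$
Such a function $h$ tends to $0$ in $L^2$. Indeed, by the energy estimate, the contribution of the sources after a large time $t_0$ is uniformly small. The solution of the homogeneous equation starting from $h(t_0)$ tends to $0$ as well. For data in $L^1\cap L^2$ this is J.~Nash's argument \cite{nash}, which only uses $\dive V=0$, and the general case follows by density, since the $L^2$ norm does not increase.

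Finally, by the Poincar\'e inequality,
$$
N(v)\leq\|\omega\|_{L^2}+\|\overline z^{\,3}\|_{L^2}+CY^{1/2}.
$$
As $Y$ is integrable, $\liminf_{t\to\infty}N(v(t))=0$. This proves Proposition~\ref{late}, and completes the proof of Theorems~\ref{th1} and~\ref{th2}. \qed

\begin{thebibliography}{99}

\bibitem{bmn} A.~Babin, A.~Mahalov and B.~Nicolaenko, Global regularity of 3D rotating Navier-Stokes equations for resonant domains, {\it Indiana University Mathematics Journal}, {\bf 48}, 1999, pages 1133--1176.

\bibitem{bc} H.~Bahouri and J.-Y.~Chemin, \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides, {\it Archive for Rational Mechanics and Analysis}, {\bf 127}, 1994, pages 159--181.

\bibitem{bl} J.~Bourgain and D.~Li, Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces, {\it Inventiones Mathematicae}, {\bf 201}, 2015, pages 97--157.

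\bibitem{ccn} S.~Cao, Z.~Chi and P.~Nie, Density of forces producing Navier-Stokes blowup, arXiv:2609.10262.

\bibitem{cg} J.-Y.~Chemin and I.~Gallagher, Large, global solutions to the Navier-Stokes equations, slowly varying in one direction, {\it Transactions of the American Mathematical Society}, {\bf 362}, 2010, pages 2859--2873.

\bibitem{cgp} J.-Y.~Chemin, I.~Gallagher and M.~Paicu, Global regularity for some classes of large solutions to the Navier-Stokes equations, {\it Annals of Mathematics}, {\bf 173}, 2011, pages 983--1012.

\bibitem{ch} A.~Cheskidov and H.~Hou, Global existence of smooth solutions to the Navier-Stokes equations for initial data with infinite energy, arXiv:2610.18797.

\bibitem{coron} J.-M.~Coron, On the controllability of 2-D incompressible perfect fluids, {\it Journal de Math\'ematiques Pures et Appliqu\'ees}, {\bf 75}, 1996, pages 155--188.

\bibitem{cmsz} J.-M.~Coron, F.~Marbach, F.~Sueur and P.~Zhang, Controllability of the Navier-Stokes equation in a rectangle with a little help of a distributed phantom force, {\it Annals of PDE}, {\bf 5}, 2019.

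\bibitem{ekeland} I.~Ekeland, On the variational principle, {\it Journal of Mathematical Analysis and Applications}, {\bf 47}, 1974, pages 324--353.

\bibitem{elgindi} T.~Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, {\it Annals of Mathematics}, {\bf 194}, 2021, pages 647--727.

\bibitem{ej} T.~Elgindi and I.-J.~Jeong, Ill-posedness for the incompressible Euler equations in critical Sobolev spaces, {\it Annals of PDE}, {\bf 3}, 2017.

\bibitem{fujii} M.~Fujii, Global solutions to the Navier-Stokes equations with large vertical velocities in $\dot B^{-1}_{\infty,\sigma}(\R^3)$, arXiv:2607.04918.

\bibitem{fk} H.~Fujita and T.~Kato, On the Navier-Stokes initial value problem I, {\it Archive for Rational Mechanics and Analysis}, {\bf 16}, 1964, pages 269--315.

\bibitem{fursikov1} A.~Fursikov, On the problem of unique solubility of a three-dimensional Navier-Stokes system for almost all initial conditions, {\it Russian Mathematical Surveys}, {\bf 36}:2, 1981, pages 169--170.

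\bibitem{fursikov2} A.~Fursikov, Control problems and theorems concerning the unique solvability of a mixed boundary value problem for the three-dimensional Navier-Stokes and Euler equations, {\it Mathematics of the USSR-Sbornik}, {\bf 43}, 1982, pages 251--273.

\bibitem{gip} I.~Gallagher, D.~Iftimie and F.~Planchon, Asymptotics and stability for global solutions to the Navier-Stokes equations, {\it Annales de l'Institut Fourier}, {\bf 53}, 2003, pages 1387--1424.

\bibitem{ks} A.~Kiselev and V.~\v Sver\'ak, Small scale creation for solutions of the incompressible two-dimensional Euler equation, {\it Annals of Mathematics}, {\bf 180}, 2014, pages 1205--1220.

\bibitem{kt} H.~Koch and D.~Tataru, Well-posedness for the Navier-Stokes equations, {\it Advances in Mathematics}, {\bf 157}, 2001, pages 22--35.

\bibitem{leilin} Z.~Lei and F.~Lin, Global mild solutions of Navier-Stokes equations, {\it Communications on Pure and Applied Mathematics}, {\bf 64}, 2011, pages 1297--1304.

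\bibitem{leiren} Z.~Lei and X.~Ren, A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing, arXiv:2611.41379.

\bibitem{leray} J.~Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, {\it Acta Mathematica}, {\bf 63}, 1934, pages 193--248.

\bibitem{miller} E.~Miller, Finite-time blowup for smooth solutions of the Navier-Stokes equations on the whole space with linear growth at infinity, arXiv:2103.12237.

\bibitem{nash} J.~Nash, Continuity of solutions of parabolic and elliptic equations, {\it American Journal of Mathematics}, {\bf 80}, 1958, pages 931--954.

\bibitem{openai} OpenAI, Finite time blowup for Navier-Stokes, manuscript, September 2026.

\bibitem{pz} M.~Paicu and Z.~Zhang, Global well-posedness for 3D Navier-Stokes equations with ill-prepared initial data, {\it Journal of the Institute of Mathematics of Jussieu}, {\bf 13}, 2014, pages 395--411.

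\bibitem{rs} G.~Raugel and G.~R.~Sell, Navier-Stokes equations on thin 3D domains. I. Global attractors and global regularity of solutions, {\it Journal of the American Mathematical Society}, {\bf 6}, 1993, pages 503--568.

\end{thebibliography}
\end{document}
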